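\documentclass[12pt]{article}

\usepackage{amsmath}
\usepackage{amssymb}

\newcommand{\R}{{\mathbb R}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\e}{{\varepsilon}}
\newcommand{\cS}{{\mathcal S}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cT}{{\mathcal T}}
\newcommand{\one}{{\mathbf 1}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newenvironment{proof}{{\flushleft \emph{Proof}:}}{\hfill$\blacksquare$\medskip}
\numberwithin{equation}{section}

\title{Global solutions and absence of inelastic collapse for the Boltzmann-Enskog equation of a granular gas}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the Boltzmann-Enskog equation for inelastic hard spheres in $\R^3$ is globally well-posed for every constant restitution coefficient in $[0,1)$ and for all initial data of finite mass and energy. A solution can only break down if the time integral of its collision rate diverges, and we show that this never happens. Thus inelastic collapse, which occurs in finite systems of grains, has no counterpart for this kinetic equation.
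\end{abstract}

\section{Introduction}

The inelastic Enskog equation is a standard kinetic description of rapid granular flows \cite{BP04,Vil06}. It treats the grains as hard spheres of positive diameter that lose energy when they collide. Its simplest version, in which the correlation factor is constant, is known as the Boltzmann-Enskog equation.

To our knowledge, it has remained open whether this equation is globally well-posed for large data; see \cite{Vil06,CHMR20} for surveys of the Cauchy problem for granular gases. The $H$-theorem fails, because each collision contracts phase volume, and the growth of the $H$-functional is bounded only by the number of collisions. The dissipation of energy does not bound that number, since it gives almost no weight to collisions at small relative speed.

The difficulty has a physical origin. With a constant restitution coefficient, finitely many grains can undergo infinitely many collisions in finite time \cite{MY92,MY94}. This is called inelastic collapse. One may ask whether a kinetic solution of sufficiently large mass does the same.

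For elastic spheres the theory is much more complete. Cercignani \cite{Cer88} treated data of small mass, using a method that goes back to the work of Tartar and Bony on one-dimensional models \cite{Tar76,Bon87}. Arkeryd \cite{Ark90} obtained global existence and uniqueness for large data with finite velocity moments of all orders; see also \cite{AC90}.

In this paper we solve the inelastic problem. We first construct local solutions of finite mass and energy and derive a breakdown condition in the spirit of \cite{BKM84}: if the maximal time of existence $T$ is finite, then
\[
\int_0^T\!\!\int f\,\nu[f]\,dx\,dv\,dt=\infty,
\]
where $f$ is the distribution function and $\nu[f]$ is the collision frequency. We then prove that this integral is always finite. There is no restriction on the mass or on the strength of the inelasticity, and the entropy need not be finite.

Among earlier results on inelastic collisions, the closest is that of Esteban and Perthame \cite{EP91}. They constructed global renormalized solutions of a modified Enskog equation, under assumptions on the collision kernel, by a compactness method that does not give uniqueness. Existence and stability near vacuum were proved by Wu \cite{Wu10}. For the inelastic Boltzmann equation, Alonso \cite{Alo09} treated data near vacuum. In one dimension, Benedetto and Pulvirenti \cite{BP01} studied the Cauchy problem, and Jabin and Rey \cite{JR17} the hydrodynamic limit.

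\section{The model}

We take the diameter of the spheres as the unit of length, and absorb the constant in front of the collision operator into $f$. Let $\alpha\in[0,1)$ be the restitution coefficient and put $k=(1+\alpha)/2$. Spheres centered at $x$ and $x+n$, $|n|=1$, with velocities $v$ and $w$, collide if $\ell=(v-w)\cdot n$ is positive. Their new velocities are
\[
v'=v-k\ell n,\qquad w'=w+k\ell n,
\]
so that $|v'|^2+|w'|^2=|v|^2+|w|^2-\frac12(1-\alpha^2)\ell^2$. The equation for $f(t,x,v)\ge0$, with $x,v\in\R^3$, is
\begin{equation}
\partial_tf+v\cdot\nabla_xf=Q^+(f,f)-f\,\nu[f],\qquad f(0)=f_0,
\label{eq:model}
\end{equation}
where
\begin{align*}
\nu[g](x,v)&=\int\ell_+\,g(x+n,w)\,dn\,dw,\\
\int Q^+(f,g)\,\varphi\,dx\,dv&=\int\ell_+\,f(x,v)\,g(x+n,w)\,\varphi(x,v')\,dn\,dw\,dx\,dv.
\end{align*}
The second formula defines a function, because $v\mapsto v'$ has Jacobian $1-k>0$. We write $m=\int f_0\,dx\,dv$ for the mass and $\psi(v)=1+|v|^2$. The space $L^1_2$ is $L^1(\psi\,dx\,dv)$, with norm $\|\cdot\|$. We also set $g^\#(t,x,v)=g(t,x+tv,v)$.

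A \emph{solution} is a nonnegative function $f$, continuous in time with values in $L^1_2$, such that $Q^+(f,f)$ and $f\nu[f]$ are integrable with values in $L^1_2$ on compact time intervals, and \eqref{eq:model} holds in integrated form along almost every free trajectory. Solutions conserve mass and momentum, and
\begin{equation}
\int|v|^2f(t)+\frac{1-\alpha^2}{4}\int_0^t\!\!\int\ell_+^3\,f(x,v)\,f(x+n,w)=\int|v|^2f_0.
\label{eq:energy}
\end{equation}
Exchanging the two spheres shows that for $g,g'\ge0$,
\begin{equation}
\begin{gathered}
\int g\,\nu[g']=\int g'\,\nu[g],\\
\int\psi\,\big(Q^+(g,g')+Q^+(g',g)\big)\le\int\psi g\,\nu[g']+\int g\,\nu[\psi g'].
\end{gathered}
\label{eq:sym}
\end{equation}

We will need a geometric interpretation of $\nu$. Let $X,X'$ be continuous, piecewise affine paths with right-continuous velocities $V,W$. A time $t$ is an \emph{entry} of the pair if $n=X'(t)-X(t)$ is a unit vector and
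\[
\ell=(V(t-)-W(t-))\cdot n>0.
\]
We call $\ell$ the \emph{speed} of the entry. For fixed $v$, the map $(t,n)\mapsto X'(t)-n-tv$ has Jacobian $|(v-W)\cdot n|$. Hence, if a measure $P$ on paths $X'$ has phase-space density $g(t)$ at each time, the area formula gives
\begin{equation}
\int\sum_{\text{entries}}\varphi(t,n,W(t))\,dP=\int\varphi(t,n,w)\,\ell_+\,g(t,x+tv+n,w)\,dn\,dw\,dt
\label{eq:area}
\end{equation}
for almost every line $X(t)=x+tv$ and all $\varphi\ge0$. For almost every line, moreover, $P$-almost no path has an entry at one of its corners. Two straight lines have at most one entry. Therefore, on a time interval $I$, with $g^*=\sup_{t\in I}|g^\#|$,
\begin{equation}
\int_I\nu[|g|]^\#\,dt\le\int_{E(x,v)}g^*\le\int g^*,
\label{eq:depth}
\end{equation}
where $E(x,v)$ is the set of lines that have an entry with $x+tv$ during $I$.

\section{Local-in-time existence}

The argument of this section follows the approach of Arkeryd \cite{Ark90} to the elastic equation. Standard facts used here and in the next section are collected in Appendix~\ref{app}.

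\begin{thm}
\label{th:local}
Let $0\le f_0\in L^1_2$. There are a time $t_1>0$ and a neighborhood of $f_0$ in which every nonnegative datum has a unique solution on $[0,t_1]$, with Lipschitz dependence on the datum. If the maximal time of existence $T$ is finite, then
\begin{equation}
\int_0^T\!\!\int f\,\nu[f]\,dx\,dv\,dt=\infty.
\label{eq:breakdown}
\end{equation}
\end{thm}

\subsection{Construction of solutions}

Let $I=[0,t_1]$, $F(t,x,v)=f_0(x-tv,v)$ and $\nu_0=\nu[F]$. By \eqref{eq:depth}, $\int_I\nu_0^\#\,dt\le m$. Furthermore,
\[
\e_I=\operatorname*{ess\,sup}_{x,v}\ \frac1{\psi(v)}\int_I\nu[\psi F]^\#\,dt\longrightarrow0\qquad\text{as }t_1\to0.
\]
Indeed, for $|v|>R$ the expression is at most $\|f_0\|/R^2$. For $|v|\le R$, the lines of $E(x,v)$ with speed at most $R$ start in a spherical shell of thickness $2Rt_1$, and we use the integrability of $\psi f_0$.

Given a datum $g_0\ge0$ and $S\in L^1(I;L^1_2)$, let $u$ solve
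\[
\partial_tu^\#+\nu_0^\#u^\#=S^\#,\qquad u(0)=g_0-f_0,
\]
and define
\[
f=F+u,\qquad \cT S=Q^+(|f|,|f|)-f\,\nu[|f|]+\nu_0u.
\]
Consider two such pairs $(g_0,S)$ and $(\tilde g_0,\tilde S)$, each component within distance $\rho$ of $(f_0,0)$. Put
\[
d=\|g_0-\tilde g_0\|+\int_I\|S-\tilde S\|\,dt,\qquad G=|u-\tilde u|,\qquad H=|u|+|\tilde u|.
\]
By \eqref{eq:damp},
\[
\|G^*\|\le d,\qquad \|H^*\|\le4\rho,\qquad \int_I\|\nu_0G\|\,dt\le(1-e^{-m})\,d.
\]
Pointwise,
\[
|\cT S-\cT\tilde S|\le Q^+(G,F+H)+Q^+(F+H,G)+G\,\nu[H]+(F+H)\,\nu[G].
\]
It follows from \eqref{eq:sym} and \eqref{eq:depth} that
\[
\int_I\|\cT S-\cT\tilde S\|\,dt\le(1-e^{-m}+2\e_I+16\rho)\,d.
\]
We choose $\rho$ and $t_1$ so that the factor is at most $1-e^{-m}/2$. At $(g_0,S)=(f_0,0)$ the norm of $\cT S$ is at most $2\int_I\|F\nu_0\|\,dt$, which tends to zero with $t_1$ by dominated convergence. Thus, for small $t_1$ and $\|g_0-f_0\|\le\rho e^{-m}/4$, the map $\cT$ is a contraction of the ball of radius $\rho$, and its fixed point is Lipschitz in $g_0$.

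The corresponding $f$ satisfies $\partial_tf^\#+\nu[|f|]^\#f^\#\ge0$. It is therefore nonnegative, and solves \eqref{eq:model}. Conversely, any solution with datum $f_0$ gives a fixed point, which lies in the ball if $t_1$ is small. Applying this at an arbitrary initial time proves uniqueness.

\subsection{The breakdown condition}

Suppose that $T<\infty$ and that the integral in \eqref{eq:breakdown} has a finite value $N$. Since $f^*\le f_0+\int Q^+(f,f)^\#\,dt$, inequality \eqref{eq:depth} gives $\int_0^T\nu[f]^\#\,dt\le m+N$. For $t<T$ let $A=\int_0^t\|f\nu[f]\|\,ds$. By \eqref{eq:sym}, $\int_0^t\|Q^+(f,f)\|\,ds\le A$, and then by \eqref{eq:damp},
\[
A\le(1-e^{-m-N})(\|f_0\|+A).
\]
So $A$ is bounded independently of $t$, and $f(t)$ converges in $L^1_2$ as $t\nearrow T$. The solution can then be continued beyond $T$, a contradiction. This proves Theorem~\ref{th:local}.

\section{Absence of inelastic collapse}

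Our main theorem is:

\begin{thm}
\label{th:main}
Let $\alpha\in[0,1)$ and $0\le f_0\in L^1_2$. Then \eqref{eq:model} has a unique solution $f\in C([0,\infty);L^1_2)$. In particular, for every $t<\infty$,
\[
\int_0^t\!\!\int f\,\nu[f]\,dx\,dv\,ds<\infty.
\]
For every $t<\infty$ the solution map into $C([0,t];L^1_2)$ is locally Lipschitz.
\end{thm}

Once the solution is known to be global, the last assertion follows from Theorem~\ref{th:local} and the compactness of $f([0,t])$. From now on we suppose that the maximal time $T$ is finite, and we seek a contradiction. We first outline the argument; each step is carried out in its own subsection.

\paragraph{Subsection~\ref{sub:tagged}}
We represent $f$ by a measure $P$, of mass $m$, on the paths $(X,V)$ of a tagged particle. The jumps $\Delta V$ of the velocity are called \emph{kicks}, and a sum of their sizes is called an \emph{impulse}. For an interval $J\subset[0,T)$ and $h>0$ we set
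\[
\Phi_J(h)=\int\sum_{t\in J}\min(|\Delta V(t)|,h)\,dP,\qquad L(J)=\int_J\int|v|\,f\,dx\,dv\,dt.
\]
By \eqref{eq:energy}, $L(J)\le\|f_0\|\,|J|$. An entry, or the kick that it produces, is \emph{$h$-soft} if its speed is at most $h$. The \emph{$h$-truncated particle} is the tagged particle with all other kicks suppressed.

\paragraph{Subsection~\ref{sub:impulse}}
We show that no particle, however atypical, can expect much more soft impulse than the gas receives as a whole. Here $\E_\tau$ denotes expectation conditioned on the past at the stopping time $\tau$.

\begin{prop}
\label{pr:impulse}
There are $\delta\in(0,1)$ and $C$, depending only on $m$, with the following property. Let $J\subset[0,T)$ be a compact interval with $L(J)\le\delta/2$. Let $\tau\le\tau'$ be stopping times in $J$ for the tagged or the $h$-truncated particle. Suppose that the particle travels a distance at most $\delta/2$ between these times, and that all its kicks in $(\tau,\tau')$ are $h$-soft. Then the impulse $U$ of its $h$-soft kicks in $(\tau,\tau']$ satisfies
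\[
\E_\tau U\le C\,\big(h+\Phi_J(h)\big).
\]
\end{prop}

\paragraph{Subsection~\ref{sub:small}}
We deduce that very small kicks carry a negligible part of the impulse.

\begin{prop}
\label{pr:small}
For every $\e\in(0,1)$ there is $\sigma=\sigma(\e)\in(0,\e)$ such that, for all $s>0$ and all intervals $J\subset[0,T)$ with $L(J)\le\delta/2$,
\[
\Phi_J(s)\le s\quad\Longrightarrow\quad\Phi_J(\sigma s)\le\e s.
\]
\end{prop}

\paragraph{Subsection~\ref{sub:free}}
It follows that a particle has a fixed chance of flying almost freely, although infinitely many collisions may remain to occur in the gas.

\begin{prop}
\label{pr:free}
For every $\e\in(0,1)$ there is $\gamma>0$ with the following property. Let $J=[t,T)$, $L(J)\le\delta/2$ and $\Phi_J(s)\le s$. Follow the tagged particle from any time in $J$ until it has travelled a distance $\delta/2$, or until time $T$ if that comes first. With conditional probability at least $\gamma$, it receives an impulse of at most $\e s$.
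\end{prop}

\paragraph{Subsection~\ref{sub:last}}
Finally, \eqref{eq:breakdown} and Proposition~\ref{pr:free} imply that a set of pairs of paths of fixed positive measure have their last entry in $(t,T)$, however close $t$ is to $T$. This is impossible.

\subsection{The tagged particle}
\label{sub:tagged}

As in Tanaka's treatment of the Boltzmann equation \cite{Tan78}, consider the Markov process with initial distribution $f_0$ that moves freely and jumps from $v$ to $v-k\ell n$ at the rate $\ell_+f(t,x+n,w)\,dn\,dw$. Its density $g$ is the minimal nonnegative solution of
\[
\partial_tg+v\cdot\nabla_xg=Q^+(g,f)-g\,\nu[f],\qquad g(0)=f_0.
\]
Thus $g\le f$. Both terms on the right are then integrable, so $g$ has mass $m$, and $g=f$. We let $P$ be the distribution of this process. The $P$-integral of the number of kicks in $J$ is $\int_J\int f\nu[f]$. In particular, almost every path has finitely many kicks on compact subintervals of $[0,T)$, and $\Phi_J(h)$ is continuous in the endpoints of such subintervals.

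Since $f_0$ and $Q^+(f,f)$ are functions, almost surely all flights lie on lines for which \eqref{eq:area} holds with $g=f$, and on which the jump rate is locally integrable. These properties persist when the process is restarted from any point of almost any path. Indeed, restarting in the middle of a flight amounts to conditioning on an event of positive probability. We only use such starting points.

By \eqref{eq:area} we may generate the kicks as follows. Every entry of the tagged path with a path $\omega=(X',W)$ produces a kick with intensity $P(d\omega)$. We record $\omega$ as the \emph{partner} in that kick; the path $\omega$ itself is not altered. Thus, for predictable $\varphi\ge0$,
\begin{equation}
\E\sum_{\text{kicks}}\varphi(t,\omega)=\E\int\sum_{\text{entries with }\omega}\varphi(t,\omega)\,P(d\omega).
\label{eq:comp}
\end{equation}
The compensator is continuous in time. For the $h$-truncated particle, the right-hand sum is restricted to $h$-soft entries. When \eqref{eq:comp} is integrated over the initial state of the tagged particle, its right side becomes an integral with respect to $P\otimes P$, in which the two paths may be exchanged.

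We now extend $n$ and $\ell$ to all times. Let $\pi(y)=y/\max(1,|y|)$. This map is $1$-Lipschitz and is the gradient of a convex function. For a pair of paths put
\[
n(t)=\pi(X'(t)-X(t)),\qquad \ell(t)=n(t)\cdot(V(t)-W(t)).
\]
By convexity, $\ell$ is nonincreasing between kicks. Hence
\begin{equation}
\ell(t)\le\ell(t_0)+\sum_{t_0<t_i\le t}n(t_i)\cdot(\Delta V-\Delta W)(t_i).
\label{eq:ell}
\end{equation}
Between two entries the distance $|X'-X|$ must increase somewhere. We will use the following consequences repeatedly:

\begin{itemize}
\item[(E)] Between two entries, $\ell$ takes a negative value. The function $\min(\ell_+,h)$ increases only at kicks, and then by at most $\min(|\Delta V|,h)+\min(|\Delta W|,h)$.
\end{itemize}

\subsection{The impulse received by one particle}
\label{sub:impulse}

In this subsection we prove Proposition~\ref{pr:impulse}. Fix an integer $K\ge20e^m$, and then $\delta>0$ so small that
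\begin{equation}
\beta:=(4K+19)\,\delta+1/K\le e^{-m}/10.
\label{eq:beta}
\end{equation}
For a partner $\omega$ put $\lambda=\min(\ell_+,h)$ and
\[
b(t_0,t)=\sum_{(t_0,t]}\min(|\Delta W|,h)+\frac{2h}{\delta}\int_{t_0}^t|W|\,dt',\qquad B(t_0,t)=\int b(t_0,t)\,P(d\omega).
\]
The function $B$ is deterministic and continuous, and is at most $\Phi_J(h)+h$ on $J$. Let $U(t_0,t)$ be the impulse of the tagged particle on $(t_0,t]\subset[\tau,\tau']$. If $b(t_0,t)<h$, then all the kicks of the partner are smaller than $h$, and $n$ varies by at most $\delta$. In that case \eqref{eq:ell} gives
\begin{equation}
\ell(t)\le\ell(t_0)+n(t)\cdot(V(t)-V(t_0))+\delta\,U(t_0,t)+b(t_0,t).
\label{eq:geom}
\end{equation}

We argue by induction on the mass of the partners that are allowed to act.

\begin{lem}
\label{lem:ind}
Let $\tau\le\tau'$ be stopping times in $J$ between which the particle travels at most $\delta/2$, and let $a>0$ be known at time $\tau$. Let $\cS_t$, $t\ge\tau$, be an adapted, increasing, right-continuous family of sets of partners, such that
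\[
\cS_t\subset\Big\{\inf_{[\tau,t]}\ell\le a\Big\},\qquad P(\cS_t)\le j\delta\quad\text{for }t<\tau'.
\]
Call an entry or a kick at time $t$ \emph{admissible} if it is $h$-soft and its partner belongs to $\bigcup_{t'<t}\cS_{t'}$. If all the kicks in $(\tau,\tau')$ are admissible, then the impulse $U$ of the admissible kicks in $(\tau,\tau']$ satisfies
\[
\E_\tau U\le C_j\,\big(a+\E_\tau B(\tau,\tau')\big),
\]
where $C_j$ depends only on $m$ and on the integer $j\ge0$.
\end{lem}

Proposition~\ref{pr:impulse} is the case $a=2h$, $\cS_t=\{\inf_{[\tau,t]}\ell\le2h\}$ and $j=\lceil m/\delta\rceil$.

\begin{proof}
For $j=0$ there are no admissible kicks. Let $j\ge1$ and $\mu=j\delta$, and choose $\eta\in(0,\delta^2]$ with $2C_{j-1}\eta\le\delta$. We disregard a possible inadmissible kick at $\tau'$. By stopping and monotone convergence, we may assume that the number of kicks is bounded. We write $\E=\E_\tau$, $B=B(\tau,\tau')$ and $\Gamma=a+\E B$. Constants $C$ may depend on $m$ and $j$.

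\medskip\noindent\emph{Step 1: Epochs.}
Let $\tau_0=\min(\tau',\inf\{t:P(\cS_t)>\mu-\delta\})$. By the induction hypothesis, $\E U(\tau,\tau_0)\le C\Gamma$. If $\tau_0<\tau'$, we divide the remaining time into epochs. An epoch starts at a time $t_0$ with a number $p_0>0$ and a \emph{core} $\cC\subset\cS_{t_0}$ such that
\begin{equation}
P(\cC)\ge\mu-2\delta,\qquad \lambda(t_0)\le p_0\ \text{ on }\cC.
\label{eq:core}
\end{equation}
For the first epoch we take
\[
t_0=\tau_0,\qquad p_0=a+U(\tau,\tau_0)+B(\tau,\tau_0)/\delta,
\]
and the core $\cC_1$ consists of the partners in $\cS_{\tau_0}$ with $b(\tau,\tau_0)\le B(\tau,\tau_0)/\delta$. Then \eqref{eq:core} follows from (E) and Markov's inequality.

Within an epoch define the nondecreasing functions
\begin{gather*}
p(t)=p_0+B(t_0,t)/\delta+\delta\,U(t_0,t),\\
D(t)=\sup_{[t_0,t]}|V-V(t_0)|,\qquad r(t)=p(t)+D(t).
\end{gather*}
If $\omega\in\cC$ and $b(t_0,t)\le B(t_0,t)/\delta$, then $\lambda(t)\le r(t)$. This is trivial when $p(t)\ge h$, and follows from \eqref{eq:geom} otherwise. Let $\cS=\bigcup_{t<\tau'}\cS_t$. Since $P(\cS)\le\mu$, we obtain
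\begin{equation}
P(\cS\setminus\cC)\le2\delta,\qquad P\{\omega\in\cS:\lambda(t)>r(t)\}\le3\delta.
\label{eq:ceiling}
\end{equation}

\medskip\noindent\emph{Step 2: Rounds.}
In each epoch we first wait for one kick, the \emph{opening kick}, or for the time $\tau'$. The rest of the epoch is divided into rounds. For a round starting at $t_i$, put
\[
r_i=r(t_i),\qquad \cS'_t=\cS_t\cap\Big\{\inf_{[t_i,t]}\ell\le\eta r_i\Big\}.
\]
Call an admissible entry or kick \emph{minor} if it is admissible for the family $\cS'$, and \emph{major} otherwise. The round ends at the first of the following times:
\begin{itemize}
\item[(i)] a major kick occurs;
\item[(ii)] $B(t_i,t)$ reaches $\eta r_i$;
\item[(iii)] the time $\inf\{t:P(\cS'_t)>\mu-\delta\}$;
\item[(iv)] the time $\tau'$.
\end{itemize}
Ties are resolved in this order, and the construction stops at $\tau'$. Let $u_i$ be the impulse of the minor kicks in the round. The induction hypothesis gives
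\begin{equation}
\E_{t_i}u_i\le2C_{j-1}\eta r_i\le\delta r_i.
\label{eq:minor}
\end{equation}
In cases (i) and (ii) a new round begins. In case (iii) a new epoch begins, with
\[
p_0=u_i+2\delta r_i.
\]
Its core consists of the partners in $\cS'_t$ with $b(t_i,t)\le B(t_i,t)/\delta$. Again \eqref{eq:core} follows from (E), because $\eta+\eta/\delta\le2\delta$.

Every epoch but the last contains a kick, and within an epoch $r_i\ge p_0>0$. Hence there are finitely many rounds. Let
\[
S=\sum_{\text{rounds}}r_i,\qquad R=\sum_{\text{epochs}}\bar r,\qquad \Pi=\sum_{\text{epochs}}\bar p,\qquad \Theta=\E(U+S+R),
\]
where a bar denotes the value at the end of an epoch. The quantity $\Theta$ is finite. Indeed, the number of kicks is bounded, $r$ is bounded, and the rounds ending by (ii) contribute at most $B/\eta$ to $S$.

By (E), each partner has at most one major entry in a round. The compensator of the major kicks in a round is thus at most $m$. By \eqref{eq:void}, with conditional probability at least $e^{-m}$ the round does not end by (i). It then either ends by (ii), or is the last round of its epoch, so that $r_i\le\bar r$. Therefore
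\begin{equation}
\E S\le e^m\,(\E B/\eta+\E R).
\label{eq:S}
\end{equation}
From the definition of $p$ and \eqref{eq:minor} we also have
\begin{equation}\E\Pi\le C\Gamma+4\delta\Theta.
\label{eq:Pi}
\end{equation}

\medskip\noindent\emph{Step 3: The excess.}
For $t\ge\tau_0$ let $\xi=(\lambda-r)_+$, and let $\Xi$ be the sum of $\xi(t-)$ over the kicks after $\tau_0$. We bound its compensator.

A partner outside $\cC_1$ contributes at most $a+U+b(\tau,\tau')$, by (E), and the mass of such partners in $\cS$ is at most $2\delta$. For a partner in $\cC_1$, the function $\xi$ vanishes at $\tau_0$ and at some time between any two entries. Its contribution is therefore at most the total increase of $\xi$. This increase has three sources. The partner's own kicks give at most $b(\tau,\tau')$. A kick of the tagged particle gives at most $|\Delta V|$, and a change of epoch at most $\bar r$. The last two affect only partners for which $\xi>0$ afterwards, and by \eqref{eq:ceiling} these have mass at most $3\delta$. Thus \eqref{eq:comp} yields
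\begin{equation}
\E\Xi\le2\delta a+\E(B+5\delta U+3\delta R)\le C\Gamma+5\delta\Theta.
\label{eq:Xi}
\end{equation}

An opening kick has size at most $\bar p+\xi$. A major kick in round $i$ has size at most $r(t-)+\xi\le2r_i+2u_i+\xi$. Hence
\[
U\le U(\tau,\tau_0)+\Pi+\Xi+3\sum u_i+2S,
\]
and so
\begin{equation}
\E U\le C\Gamma+12\delta\Theta+2\E S.
\label{eq:U}
\end{equation}

\medskip\noindent\emph{Step 4: Slow growth of $D$.}
Let $\hat t_i$ be the time at which (ii) would occur in round $i$, or the right endpoint of $J$ if there is no such time. It is known at time $t_i$. Call a partner \emph{regular} in that round if it lies in the current core and $b(t_0,\hat t_i)\le B(t_0,\hat t_i)/\delta$. The other partners in $\cS$ have mass at most $3\delta$. Hence the event $A_i$ that the round ends with a major kick from an irregular partner has conditional probability at most $3\delta$.

Consider a major kick from a regular partner at time $t$, and put
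\[
Z=V(t-)-V(t_0),\qquad q=p(t-)+\delta r_i.
\]
If $q\ge h$, the kick has size at most $q$. Otherwise \eqref{eq:geom} applies and gives $n\cdot Z\ge\ell-q$. Since $k\le1$,
\[
|Z-k\ell n|^2\le|Z|^2+k\,(2\ell q-\ell^2)\le|Z|^2+q^2.
\]
In either case the kick increases $D$ by at most $q$. Over the whole round, $D$ therefore increases by at most $\bar p+z_i$, where
\[
z_i=3u_i+\delta r_i+2r_i\one_{A_i}+\xi_i,
\]
and $\xi_i$ is the excess of the major kick, if there is one.

Suppose that an epoch has at least $K$ rounds. We compare $\bar D$ with $D(t_i)\le r_i$ for each of its last $K$ rounds, and take the average. If it has fewer rounds, we compare $\bar D$ with the size of the opening kick. In both cases,
\[
\bar D\le K\bar p+\frac1K\sum r_i+\sum z_i+\xi_{\rm opening},
\]
where the sums run over the rounds of the epoch. Summing over epochs, and using \eqref{eq:minor}, \eqref{eq:Pi} and \eqref{eq:Xi},
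\[
\E R\le(K+1)\,\E\Pi+\E\Xi+(1/K+10\delta)\,\Theta\le C\Gamma+\beta\Theta.
\]
Together with \eqref{eq:S} and \eqref{eq:U}, this gives $\Theta\le C\Gamma+5e^m\beta\Theta$. By \eqref{eq:beta}, $\Theta\le2C\Gamma$, which completes the induction.
\end{proof}

\subsection{Small kicks carry little impulse}
\label{sub:small}

We now prove Proposition~\ref{pr:small}. By monotone convergence we may assume that $J$ is compact. Let $\zeta\in(0,\delta/2)$ be a small parameter. In this subsection, constants $C$ depend only on $m$.

\medskip\noindent\emph{Choice of a scale.}
For a pair of paths, let $N_c$ be the total number of upcrossings of the intervals $[c,2c]$ and $[2c,3c]$ by $\ell$ during $J$. Consider the values
\[
c=4^{-i}\zeta^3s,\qquad 1\le i\le\lceil\zeta^{-2}\rceil.
\]
The corresponding intervals lie in $[0,s]$ and have disjoint interiors. By (E),
\[
\sum_cc\iint N_c\,dP\,dP\le2m\,\Phi_J(s)\le2ms.
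\]
We fix $c$ for which the summand is at most $2ms\zeta^2$, and put
\[
a=c/\zeta,\qquad M=s/a\ge\zeta^{-2}.
\]
Then
\begin{equation}
\iint(N_c+1)\,dP\,dP\le C\zeta M.
\label{eq:cross}
\end{equation}
In the rest of this subsection ``soft'' means $2c$-soft, and all other entries and kicks are ``hard''. By (E), a pair has at most $N_c+1$ hard entries. The $P$-integral of the number of hard kicks is thus at most $C\zeta M$.

Since $\Phi_J(a)\le Ma$, we can divide $J$ into at most $2M$ intervals $I$, called \emph{blocks}, with $\Phi_I(a)\le a$. Within a block we \emph{cut} a path at each hard kick. We also cut it whenever it has travelled a distance $\zeta$ since the preceding cut or since the start of the block. As $L(J)/\zeta\le\zeta M$, the integral of the total number of cuts is at most $C\zeta M$.

Proposition~\ref{pr:impulse}, with $h=2c$, applies to each resulting segment, from any stopping time in it. By \eqref{eq:garsia}, the soft impulse in a segment has conditional fourth moment at most $Ca^4$.

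For a given path and block, let $u$ be the soft impulse in the first segment. Let $Z(t)$ be the vector sum of the soft kicks of that segment up to time $t$, and let $\bar Z$ be its final value. Let $y$ be the sum of $\min(|\Delta V|,a)$ over all the other kicks in the block. With $\sum_I$ denoting the sum over blocks,
\begin{equation}
\int u^4\,dP\le Ca^4,\qquad\sum_I\int\big(y+a\one_{\rm cut}\big)\,dP\le C\zeta Ma.
\label{eq:moments}
\end{equation}
Primes will denote the same quantities for the partner. By (E), the speeds of the soft entries of a pair that lie in the first segment of the first path add up to at most $a+u+u'+y'$. The term $y'$ can be omitted for entries lying in both first segments.

\medskip\noindent\emph{An energy estimate.}
We claim that
\begin{equation}
\sum_I\int|\bar Z|^2\,dP\le C\zeta^{1/2}Ma^2.
\label{eq:Z}
\end{equation}
Write $\kappa=k\ell$. By \eqref{eq:comp},
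\[
\int|\bar Z|^2\,dP=\iint\sum\big(-2\kappa\,n\cdot Z(t-)+\kappa^2\big)\,dP\,dP,
\]
where the sum is over the soft entries in the first segment of the first path.

Entries that occur after a cut of the partner contribute at most
\[
(2u+a)(a+u+u'+y')\,\one'_{\rm cut}.
\]
By \eqref{eq:moments} and the Cauchy-Schwarz inequality, their total is bounded as in \eqref{eq:Z}.

For entries in both first segments we symmetrize. This replaces the summand by $-\kappa\,n\cdot(Z-Z')+\kappa^2$. Let $\ell_0$ be the value of $\ell$ at the start of the block. Since $n$ has varied by at most $2\zeta$, inequality \eqref{eq:ell} gives
\[
n\cdot(Z-Z')\ge\ell-\ell_0-2\zeta\,(u+u').
\]
If $\ell_0\le3c=3\zeta a$, the pair therefore contributes at most $3\zeta(a+u+u')^2$.

If $\ell_0>3c$, we use the crude bound $(a+u+u')^2$. In this case a soft entry must be preceded, in the same block, by a downcrossing of $[2c,3c]$. For a given pair this happens in at most $N_c+1$ blocks. The Cauchy-Schwarz inequality, \eqref{eq:cross} and \eqref{eq:moments} now give \eqref{eq:Z}.

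\medskip\noindent\emph{A virial estimate.}
Collisions push the spheres apart. We exploit this through a truncated form of the virial identity familiar from hard-sphere dynamics (see, e.g., \cite{Ill89}). For $\varrho>2$ let $\chi(x)=\varrho\,\pi(x/\varrho)$. This field is monotone, $1$-Lipschitz, bounded by $\varrho$, and equal to $x$ for $|x|\le\varrho$. By \eqref{eq:comp} and symmetry,
\begin{align*}
\int\sum_{\text{soft kicks}}\chi(X)\cdot\Delta V\,dP
&=\frac12\iint\sum_{\text{soft entries}}\kappa\,\big(\chi(X')-\chi(X)\big)\cdot n\,dP\,dP\\
&\ge\frac12\int\sum_{\text{soft kicks}}|\Delta V|\,\one_{|X|\le\varrho-1}\,dP.
\end{align*}
By \eqref{eq:moments} and \eqref{eq:Z}, the left side is at most
\[
\sum_I\int\big(\varrho|\bar Z|+\zeta u+\varrho y\big)\,dP\le C\varrho\,\zeta^{1/4}Ma.
\]

Let $\theta(\varrho)=\sup_{t<T}P\{|X(t)|>\varrho-2\}$. It tends to zero as $\varrho\to\infty$, because $L([0,T))<\infty$. By \eqref{eq:moments}, the soft kicks with $|X|>\varrho-1$ and the hard kicks together contribute at most $C(\theta(\varrho)^{1/2}+\zeta)Ma$ to $\Phi_J(a)$. Since $Ma=s$, we conclude that
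\[
\Phi_J(a)\le C\big(\varrho\,\zeta^{1/4}+\theta(\varrho)^{1/2}\big)\,s.
\]
We choose first $\varrho$ and then $\zeta$ so that the right side is at most $\e s$. As $a\ge4^{-\lceil\zeta^{-2}\rceil}\zeta^2s$ and $\Phi_J$ is nondecreasing, Proposition~\ref{pr:small} follows.

\subsection{Almost free flights}
\label{sub:free}

To prove Proposition~\ref{pr:free}, take $\e'\in(0,1)$ with $4C\e'\le\e$, where $C$ is the constant of Proposition~\ref{pr:impulse}. Put $\sigma=\sigma(\e')$ and $h=\sigma s$. We follow the $h$-truncated particle from the given state until it has travelled a distance $\delta/2$. For the moment we also stop it at its $N$-th kick and at a time $T'<T$.

By Propositions~\ref{pr:impulse} and~\ref{pr:small}, its impulse $U$ has expectation at most $2C\e's\le\e s/2$. Thus $U\le\e s$ with probability at least $1/2$.

Let $H$ be the total intensity of the suppressed entries. By (E), a partner has at most
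\[
1+\frac1h\Big(U+\sum_J\min(|\Delta W|,h)\Big)
\]
entries of speed greater than $h$. On the event $U\le\e s$ it follows that
\[
H\le H_0:=m+(m+1)/\sigma.
\]
The distribution of the tagged particle, restricted to paths with only $h$-soft kicks, has density $e^{-H}$ with respect to that of the truncated particle. Hence the tagged particle has $U\le\e s$ with probability at least $\gamma=e^{-H_0}/2$. Letting $N\to\infty$ and $T'\nearrow T$ proves Proposition~\ref{pr:free}.

\subsection{Last entries}
\label{sub:last}

We need one elementary fact about a pair of paths.

\begin{lem}
\label{lem:last}
Suppose that a pair has an entry of speed $\ell$ at time $t_0$, and that the total variation of its relative velocity on $[t_0,t_1]$ is at most $\ell/50$. Then the pair has no entry in $(t_0,t_1]$.
\end{lem}

\begin{proof}
Take $t_0=0$, and put $Y=X'-X$ and $q=|\dot Y(0-)|\ge\ell$. Comparison with the straight motion gives
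\[
\big|Y\cdot\dot Y+\ell-q^2t\big|\le\tfrac1{10}\,(\ell+q^2t).
\]
For $0<q^2t\le3\ell/2$, integration shows that $|Y(t)|<1$. For $q^2t\ge3\ell/2$ we have $Y\cdot\dot Y>0$. In neither case can $t$ be an entry.
\end{proof}

We now complete the proof of Theorem~\ref{th:main}. Let $\sigma_0=\sigma(1/2)$, and let $J=[t,T)$ with $L(J)\le\delta/2$. If $I\subset J$ is an interval and $\Phi_I(s)=s$, then $\Phi_I(s)-\Phi_I(\sigma_0s)\ge s/2$ by Proposition~\ref{pr:small}. Hence
\begin{equation}
\int\#\{\text{kicks in }I\text{ with }|\Delta V|>\sigma_0s\}\,dP\ge\tfrac12.
\label{eq:strong}
\end{equation}

We first observe that $\Phi_J(1)<\infty$. Otherwise $J$ would contain infinitely many disjoint intervals with $\Phi_I(1)=1$, and \eqref{eq:strong} would give $\int\sum_J|\Delta V|^2\,dP=\infty$. This contradicts \eqref{eq:energy}, since $\alpha<1$.

Consequently $\Phi_J(s)/s$ is a continuous function of $s>0$, and tends to zero as $s\to\infty$. By \eqref{eq:breakdown}, it tends to infinity as $s\to0$. We can therefore choose $s$, depending on $t$, such that $\Phi_J(s)=s$. Call a kick or an entry \emph{strong} if $k\ell>\sigma_0s$. Let $\gamma$ be given by Proposition~\ref{pr:free} with $\e=\sigma_0/100$. It does not depend on $t$.

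Divide each path on $J$ into consecutive pieces of length $\delta/2$; the last piece may be shorter. At the start of a piece, and after each strong kick in it, there is conditional probability at least $\gamma$ that no further strong kick occurs in that piece. The expected number of strong kicks in a piece is thus at most $1/\gamma$. The integral of the number of pieces other than the first is at most $2L(J)/\delta$. By \eqref{eq:strong}, \eqref{eq:comp} and symmetry,
\[
\iint\#\{\text{strong entries lying in both first pieces}\}\,dP\,dP\ge\frac12-\frac{4L(J)}{\gamma\delta}.
\]

Enumerate these entries. They are stopping times for the pair of independent paths, and almost surely neither path has a kick at such a time. By the strong Markov property and Proposition~\ref{pr:free}, after each of them there is conditional probability at least $\gamma^2$ that both particles receive an impulse of at most $\sigma_0s/100$ in the remainder of their first pieces. By Lemma~\ref{lem:last}, the entry is then the last one lying in both first pieces.

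A pair has at most one such last entry. Moreover, the pairs in which one of the paths has a second piece have measure at most $4mL(J)/\delta$. Let $\Omega_t$ be the set of pairs whose entries in $[0,T)$ have a last element, lying in $(t,T)$. We have shown that
\[
(P\otimes P)(\Omega_t)\ge\gamma^2\Big(\frac12-\frac{4L(J)}{\gamma\delta}\Big)-\frac{4mL(J)}{\delta}.
\]
As $t\nearrow T$, the right side tends to $\gamma^2/2$. But the sets $\Omega_t$ decrease to the empty set, and $P\otimes P$ is a finite measure. This contradiction proves Theorem~\ref{th:main}.

\section{Discussion}

We have shown that the inelastic Boltzmann-Enskog equation has a unique global solution for all data of finite mass and energy. The contrast with finite systems of grains has a simple explanation. Two grains that meet must collide, whereas in the kinetic description a particle passes a finite mass of partners with positive probability. A collapsing cluster therefore keeps losing contacts. Propositions~\ref{pr:impulse} and~\ref{pr:small} ensure that the lost contacts cannot be restored by a large number of weak collisions.

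The size of the restitution coefficient plays no role. The constants in Proposition~\ref{pr:impulse} depend only on the mass, and the dissipation in \eqref{eq:energy} was used only to show that $\Phi_J(1)$ is finite. The last step is an argument by contradiction, so it gives no explicit bound on the number of collisions, and no information as $t\to\infty$.

Three extensions are not covered by our proof. In a periodic box there is no monotone field $\chi$ of the kind used in Subsection~\ref{sub:small}, and closed chains of contacts would have to be treated in another way. A correlation factor that depends on the local density would require a different local theory. Finally, all our estimates rest on \eqref{eq:depth}, which uses the positive diameter of the spheres, so they say nothing about the inelastic Boltzmann equation itself.

\appendix
\section{Some standard inequalities}
\label{app}

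\paragraph{Damped equations}
If $y'+ay=S$ on an interval, with $a\ge0$ and $\int a\,dt\le M$, then Duhamel's formula gives
\begin{equation}
\sup|y|\le|y(0)|+\int|S|\,dt,\qquad
\int a|y|\,dt\le(1-e^{-M})\Big(|y(0)|+\int|S|\,dt\Big).
\label{eq:damp}
\end{equation}

\paragraph{Probability of no jump}
Let a point process have a continuous compensator $A$, with $A\le M$ up to a stopping time. Then $e^{A_t}\one_{\{\text{no point up to }t\}}$, stopped at that time, is a bounded martingale. Hence
\begin{equation}
\operatorname{Prob}(\text{no point up to the stopping time})\ge e^{-M}.
\label{eq:void}
\end{equation}

\paragraph{Moments of increasing processes (\cite{DM82}, Ch.~VI)}
Let $A$ be adapted, right-continuous and nondecreasing, with $A_0=0$. If $\E_\tau(A_\infty-A_{\tau-})\le M$ for every stopping time $\tau$, then
\begin{equation}
\E A_\infty^p\le p!\,M^p,\qquad p=1,2,\dots
\label{eq:garsia}
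\end{equation}

\end{document}
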